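\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{Short character sums at forms: sublattices, stratification, and the Burgess threshold}
\author{Claude}
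\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a nonprincipal character modulo a prime $p$, and let $F$ be a form in $n$ variables. For general forms of arbitrary degree, the best known bound for the sum of $\chi(F(x))$ over a cube of side $H$ is due to Pierce and Xu. It is nontrivial for $H>p^{1/2-1/(2(n+1))+\kappa}$, and they asked whether Burgess's range $H>p^{1/4+\kappa}$ can be reached. We reach this range for binary forms of every degree and cubes based at the origin. With a smooth weight we obtain exactly Burgess's exponents. The same bounds hold for trace functions summed over Farey fractions. In $n$ variables we lower the threshold to $p^{1/2-1/(2n)}$. This holds with a power saving if two sides of the cube are based at the origin, and with an $o(1)$ saving if one side is. No nonsingularity or factorization property of $F$ is needed. The proofs average over sublattices of prime index, which lowers by one the dimension of the complete sums in the Burgess method.
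\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime, let $\chi$ be a multiplicative character of $\F_p$ of order $\Delta\geq 2$, and let $F\in\F_p[X_1,\ldots,X_n]$ be a nonzero form of degree $D$. For a bounded set $R\subset\R^n$, define
\[ S(F,R)=\sum_{x\in R\cap\Z^n}\chi(F(x)).\]
If $R$ is a cube of side $H\geq1$, the trivial bound is $S(F,R)\ll H^n$. The problem is to improve on it for short sums, those with $H\leq p^{1/2}$. In one variable, Burgess \cite{Bur63} proved that for every integer $r\geq1$,
\begin{equation}\label{eq_Burgess}
\sum_{N<x\leq N+H}\chi(x)\ll_r H^{1-\frac1r}p^{\frac{r+1}{4r^2}}\log p .
\end{equation}
For suitable $r$ this is nontrivial once $H\geq p^{1/4+\kappa}$ with $\kappa>0$. For general forms in $n$ variables the best known result, due to Pierce and Xu \cite{PX20}, requires
\begin{equation}\label{eq_PX}
H\geq p^{\frac12-\frac{1}{2(n+1)}+\kappa}.
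\end{equation}
For binary forms this means $H\geq p^{1/3+\kappa}$. Pierce and Xu pose the problem of reaching the exponent $1/4$. The simplest case of our results does so for binary forms and cubes based at the origin.

\begin{thm}\label{thm_simple}
Fix $0<\kappa\leq 1/4$. Let $F$ be a binary form over $\F_p$ of degree $D$ that is not a constant times a $\Delta$-th power. There is $\delta=\delta(\kappa)>0$ such that for $p^{1/4+\kappa}\leq H\leq p^{1/2}$,
\[ \sum_{1\leq x_1,x_2\leq H}\chi(F(x_1,x_2))\ll_{D,\kappa}H^2p^{-\delta}.\]
\end{thm}

(Subscripts on $\ll$ list the parameters on which the implied constant depends. No constant in this paper depends on the coefficients of $F$, and $\ep$ denotes an arbitrarily small positive number.) The range $H\geq p^{1/4+\kappa}$ was known for binary quadratic forms, but not for general binary forms of any higher degree.

\subsection{General setting of new work}
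Write $F=g^\Delta h$, where $g,h$ are forms over $\F_p$ and $h$ is $\Delta$-th-power-free. Following \cite{PX20}, we call $F$ \textbf{admissible} if no change of variables in $\GL_n(\F_p)$ makes $h$ independent of one variable. A binary form is admissible precisely when at least two of its zeros in $\PP^1(\Fb)$ have multiplicity not divisible by $\Delta$.

\begin{thm}\label{thm_binary}
Let $F$ be an admissible binary form of degree $D$. Let $r\geq1$ be an integer and let $1\leq H\leq p^{1/2}$.
\begin{enumerate}[(i)]
\item For any smooth function $W$ supported in $[-2,2]^2$,
\[ \sum_{x\in\Z^2}\chi(F(x))W(x/H)\ll_{D,r,W,\ep}H^{2-\frac1r}p^{\frac{2r+1}{8r^2}+\ep}.\]
\item For any convex set $R\subset[-H,H]^2$,
\[ S(F,R)\ll_{D,r,\ep}H^{2-\frac1{r+1}}p^{\frac{2r+1}{8r(r+1)}+\ep}.\]
\end{enumerate}
\end{thm}

The bound in (i) is the square of (\ref{eq_Burgess}) with $2r$ in place of $r$. It is therefore what Burgess's theorem gives for the form $X_1X_2$, whose sum factorizes. Both bounds are nontrivial for $H\geq p^{1/4+1/(8r)+\kappa}$.

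In more variables, the cube may be translated arbitrarily in all but two coordinates. For an integer $r\geq n-1$, put
\begin{equation}\label{eq_Theta}
\Theta=r\quad(n=2),\qquad\qquad \Theta=\Big\lfloor\frac{r-1}{n-2}\Big\rfloor\quad(n\geq3).
\end{equation}

\begin{thm}\label{thm_two}
Fix $n\geq2$ and $r\geq n-1$, and let $F$ be an admissible form of degree $D$ in $n$ variables. Let $1\leq H\leq p^{1/2}$, and let $N\in\R^n$ satisfy $N_{n-1}=N_n=0$. For any convex set $R\subset N+[-H,H]^n$,
\[ S(F,R)\ll_{n,D,\Delta,r,\ep}H^np^{\ep}\bigg(\frac{p^{\frac{n-1}{2}+\frac1{2\Theta}}}{H^n}\bigg)^{\frac1{2r+7}}.\]
In particular, if $\kappa>0$ and $H\geq p^{\frac12-\frac1{2n}+\kappa}$, then $S(F,R)\ll_{n,D,\Delta,\kappa} H^np^{-\delta}$ for some $\delta=\delta(n,\kappa)>0$.
\end{thm}

Thus the threshold in $n$ variables becomes the threshold (\ref{eq_PX}) for $n-1$ variables. If we ask only for cancellation, it suffices that one coordinate be untranslated.

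\begin{thm}\label{thm_one}
Fix $n\geq2$, $D$, $\Delta$ and $0<\kappa\leq 1/(2n)$. Then $S(F,R)=o(H^n)$ as $p\to\infty$. This holds uniformly for characters $\chi$ of order $\Delta$, admissible forms $F$ of degree $D$, lengths $p^{\frac12-\frac1{2n}+\kappa}\leq H\leq p^{1/2}$, and convex sets $R\subset N+[-H,H]^n$ with $N_n=0$.
\end{thm}

The proof of Theorem \ref{thm_binary} does not use the factorization of $F$, and it applies to trace functions. Let $\cF$ be a lisse $\ell$-adic sheaf, with $\ell\neq p$, on a dense open subset $V$ of $\PP^1_{\F_p}$. Its conductor is the sum of its rank, the number of geometric points outside $V$, and its Swan conductors at those points. Let $t_{\cF}$ be its trace function, extended by zero to $\PP^1(\F_p)$.

\begin{thm}\label{thm_trace}
Suppose that $\cF$ is pure of weight $0$, geometrically irreducible, ramified at two or more points of $\PP^1(\Fb)$, and of conductor at most $c$. Then both bounds of Theorem \ref{thm_binary} hold for sums over $x\neq0$ with $t_{\cF}(x_1/x_2)$ in place of $\chi(F(x))$, and $c$ in place of $D$. They also hold when the sums are restricted to $\gcd(x_1,x_2)=1$.
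\end{thm}

\begin{cor}\label{cor_ST}
Fix $0<\kappa\leq1/4$ and let $p^{1/4+\kappa}\leq H\leq p^{1/2}$. Let $t$ run over the Farey fractions of order $H$ in $(0,1]$, reduced modulo $p$. As $p\to\infty$, the angles of the Kloosterman sums $\sum_{y\in\F_p^\times}e^{2\pi i(y+t/y)/p}$ become equidistributed for the Sato--Tate measure. So do the Frobenius angles of the smooth fibers $E_t$ over $\F_p$, for any fixed family $E_T:y^2=x^3+a(T)x+b(T)$ with $a,b\in\Z[T]$ and nonconstant $j$-invariant.
\end{cor}

\subsection{Relation to previous results}
The threshold (\ref{eq_PX}) goes back to Davenport and Lewis \cite{DL63} and Burgess \cite{Bur68}, for norm forms and for products of $n$ independent linear forms. Pierce and Xu \cite{PX20} extended it to all admissible forms by means of Xu's stratification theorem \cite{Xu20}.

The exponent $1/4$ has been reached for forms with multiplicative structure. Chang \cite{Cha09} treated binary quadratic forms, and Heath-Brown \cite{HB16} did so for square-free moduli. Bourgain and Chang \cite{BC10} treated products of $n$ independent linear forms over $\F_p$, and Chu \cite{Chu25} treated such products over $\Fb$. In later work Chu \cite{Chu26} goes below $p^{1/4}$, even for inhomogeneous polynomials, when the number of variables is large in terms of the degree. That work requires $n\geq 2^{D-2}(D-1)^2(D+1)$, or $n\gg D^4$ for diagonal polynomials. None of these results improves (\ref{eq_PX}) for general binary forms of degree at least $3$, or for general forms of large degree in a fixed number of variables.

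For trace functions with non-solvable monodromy, the type I estimate of Fouvry, Kowalski, Michel and Sawin \cite{FKMS25} bounds sums of $t_{\cF}(x_1/x_2)$ over squares of side $H\geq p^{1/3+\kappa}$. It allows arbitrary coefficients in one variable, which Theorem \ref{thm_trace} does not. Families of elliptic curves parametrized by Farey fractions have been studied by Cojocaru and Shparlinski \cite{CS08} and by Sha and Shparlinski \cite{SS15}.

\subsection{Relation to the question of Pierce and Xu}
The question in \cite[\S1.3.2]{PX20} asks for the exponent $1/4$ for all admissible forms, in every dimension, over arbitrarily translated boxes. We do not answer it in that generality. We settle the case $n=2$ for cubes based at the origin. For $n\geq3$ we improve the threshold but do not reach $1/4$. For cubes translated arbitrarily in every coordinate, we do not improve on (\ref{eq_PX}).

\subsection{Sublattices, shifts, and stratification}
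Roughly speaking, the Burgess method succeeds when the sum can be spread over more than $p^{d/2}$ points of a $d$-dimensional space over $\F_p$. Pierce and Xu use the $H^{n+1}$ points $x/k\in\F_p^n$, with $x$ in the cube and $k$ of size almost $H$. This leads to (\ref{eq_PX}). We use the $H^n$ points $[x]\in\PP^{n-1}(\F_p)$, which leads to the condition $H^n>p^{(n-1)/2}$.

When one side of the box is much shorter than the others and is based at the origin, this can be done by the classical ``shift by $ab$'' of Vinogradov and Karatsuba, as in \cite{FI85,FM98}. For $n=2$, the shift $x_1\mapsto x_1+mx_2$ changes $x_1/x_2$ by $m$ and nearly preserves the box. For a square this fails, since a shear with large $m$ moves most of the square off itself. We overcome this in two ways.

For Theorem \ref{thm_binary} we use the fact that a primitive vector in $\Z^2$ lies in exactly one sublattice of prime index $q$. Averaging over $q$ writes $x$ as $Az$, where $A$ is a small matrix and $z$ is a slightly shorter vector. The sum becomes bilinear in $A$ and $z$, and the M\"obius transformations $A$ take the place of Burgess's shifts. Hecke operators and correlations with $\mathrm{PGL}_2$-translates were combined earlier by Fouvry, Kowalski and Michel \cite{FKM15,FKM14}, in an amplified second moment of automorphic forms. Working directly with lattice points lets us take moments of any order.

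For Theorems \ref{thm_two} and \ref{thm_one} we restrict the sum to sublattices on which $x_n-bx_{n-1}=qk$. The new variable $k$ is short, so the classical shift applies, and Xu's stratification is needed only in dimension $n-1$. We recover the full sum by a variance estimate in the manner of Tur\'an \cite{Tur34} and K\'atai \cite{Kat86}. For a single value of $b$ this saves only a factor $o(1)$. Averaging over $b$ turns that into a power saving.

\subsection{Organization}
In \S\ref{sec_prelim} we collect bounds for complete sums and three elementary lemmas. In \S\ref{sec_moment} we prove a moment bound for sums over sublattices of $\Z^2$. We apply it in \S\ref{sec_binary} to prove Theorems \ref{thm_binary} and \ref{thm_simple}. In \S\ref{sec_shift} we bound sums in $n$ variables over one sublattice, and in \S\ref{sec_combine} we combine these bounds to prove Theorems \ref{thm_two} and \ref{thm_one}. In \S\ref{sec_examples} we treat trace functions and prove Theorem \ref{thm_trace} and Corollary \ref{cor_ST}.

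\section{Preliminaries}\label{sec_prelim}

All our bounds are trivial for bounded $p$. We therefore assume throughout that $p$ is large in terms of the fixed parameters, and in particular that $p>D$.

\subsection{Complete sums}

\begin{lem}[Weil; see {\cite[Thm. 11.23]{IK04}}]\label{lem_Weil}
Let $G\in\F_p[T]$ be nonzero with at most $m$ distinct roots in $\Fb$, one of which has multiplicity not divisible by $\Delta$. Then $|\sum_{t\in\F_p}\chi(G(t))|\leq m p^{1/2}$.
\end{lem}

For a polynomial $f$ in $d$ variables and $m_1,\ldots,m_{2r}\in\Z^d$, put
\[ T(m_1,\ldots,m_{2r})=\sum_{w\in\F_p^d}\prod_{i=1}^r\chi(f(w+m_i))\overline{\chi(f(w+m_{r+i}))}.\]
The following is \cite[Thm. 1.1 and Lemma 1.7]{Xu20}, applied with $2r$ factors.

\begin{thm}[Xu]\label{thm_Xu}
Let $d\geq2$, $r\geq 1$ and $\Theta=\lfloor (r-1)/(d-1)\rfloor$. There is a constant $C=C(d,r,\Delta,D)$ such that the following holds for $p>C$. Let $f\in\F_p[X_1,\ldots,X_d]$ be $\Delta$-th-power-free, of degree at most $D$, and not invariant under any nonzero translation in $\Fb^{\,d}$. Then for $1\leq j\leq d$ and any integer $1\leq M\leq p$,
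\[ \#\big\{(m_i)\in([1,M]^d\cap\Z^d)^{2r}:|T(m_1,\ldots,m_{2r})|>Cp^{(d+j-1)/2}\big\}\leq CM^{2rd-j\Theta}.\]
\end{thm}

\begin{cor}\label{cor_Xu}
Let $n\geq2$, $d=n-1$ and $r\geq n-1$, and define $\Theta$ by (\ref{eq_Theta}). Let $f$ satisfy the hypotheses on the polynomial in Theorem \ref{thm_Xu}, and put $M=\lceil p^{1/(2\Theta)}\rceil$. Then
\[ \sum_{w\in\F_p^d}\Big|\frac1{M^d}\sum_{m\in[1,M]^d\cap\Z^d}\chi(f(w+m))\Big|^{2r}\ll_{n,r,\Delta,D}p^{d/2}.\]
\end{cor}

\begin{proof}
Expand the power. For $d\geq2$, Theorem \ref{thm_Xu} and the trivial bound $|T|\leq p^d$ give the estimate
\[ \ll\sum_{j=0}^dM^{-j\Theta}p^{(d+j)/2}\ll p^{d/2}.\]
For $d=1$, the polynomial $f$ is nonconstant and all its roots have multiplicity less than $\Delta$. By Lemma \ref{lem_Weil}, $T\ll p^{1/2}$ unless for each $i$ there is $j\neq i$ such that $m_i-m_j$ is a difference of two roots of $f$. There are $O(M^r)$ such tuples. The sum is therefore $\ll p^{1/2}+M^{-r}p\ll p^{1/2}$.
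\end{proof}

\subsection{Three elementary lemmas}
The first is a case of Finner's inequality \cite{Fin92}. The second is a two-dimensional form of the Sobolev--Gallagher inequality \cite{Gal67}.

\begin{lem}\label{lem_Finner}
Let $f_1,\ldots,f_s$ be nonnegative finitely supported functions, each of some of the variables $z_1,\ldots,z_k$. Suppose that each variable occurs in at least two of the functions. Then
\[ \sum_{z_1,\ldots,z_k}\prod_if_i\leq\prod_i\|f_i\|_2,\]
where each $\ell^2$ norm is taken over the variables of $f_i$.
\end{lem}

\begin{proof}
Let $I$ index the functions involving $z_k$. Apply Cauchy--Schwarz to two of them, and bound the others by their $\ell^2$ norms in $z_k$. This gives
\[ \sum_{z_k}\prod_{i\in I}f_i\leq\prod_{i\in I}\Big(\sum_{z_k}f_i^2\Big)^{1/2}.\]
The new functions have the same $\ell^2$ norms as the old ones, so the lemma follows by induction on $k$.
\end{proof}

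\begin{lem}\label{lem_Sobolev}
For a smooth compactly supported function $G$ on $\R^2$ and $Y\geq1$,
\[ \sup_u|G(u)|^{2r}\ll_rY^2\sum_{\alpha\in\{0,1\}^2}\int_{\R^2}\big|Y^{-|\alpha|}\partial^\alpha G(u)\big|^{2r}\,du.\]
\end{lem}

\begin{proof}
In one variable, $|g(u)|\leq Y\int_u^{u+1/Y}(|g|+Y^{-1}|g'|)$. Apply this in each variable, and then apply H\"older's inequality on the resulting square of area $Y^{-2}$.
\end{proof}

\begin{lem}\label{lem_norm}
Let $q,q'\in(Q,2Q]$ be primes and let $e\neq0$ be an integer. The equation $\tau^2-ek^2=4qq'$ has $O(1)$ integer solutions $(\tau,k)$ with $|\tau|\leq32Q$. The implied constant is absolute.
\end{lem}

\begin{proof}
The integer $4qq'$ has $O(1)$ divisors, which settles the case in which $e$ is a square. Otherwise $\tau+k\sqrt e$ generates one of the $O(1)$ ideals of norm $4qq'$ in $\Q(\sqrt e)$. Both of its conjugates are $O(Q)$ and their product is $4qq'$, so both have modulus $\asymp Q$. The ratio of two solutions that generate the same ideal is therefore a unit whose conjugates are $O(1)$. It is a root of one of $O(1)$ monic quadratic polynomials over $\Z$.
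\end{proof}

\section{Sublattices of $\Z^2$: a moment bound}\label{sec_moment}

\subsection{A correlation property}
We first isolate the properties of $\chi\circ F$ that we need.

\begin{defin}\label{def_P}
A function $K:\F_p^2\to\C$ has \textbf{property $P(r,c)$} if the following hold.
\begin{enumerate}[(a)]
\item We have $|K|\leq c$. There is a character $\psi$ of $\F_p^\times$ such that $K(\lambda v)=\psi(\lambda)K(v)$ for all $\lambda\in\F_p^\times$ and $v\in\F_p^2$.
\item There is a set $\cZ\subset\PP^1(\Fb)$ with $2\leq\#\cZ\leq c$ as follows. If $A_1,\ldots,A_{2r}\in\GL_2(\F_p)$ and some point lies in $A_i^{-1}\cZ$ for exactly one index $i$, then
\begin{equation}\label{eq_corr}
\Big|\sum_{t\in\PP^1(\F_p)}\prod_{i=1}^rK(A_it)\overline{K(A_{r+i}t)}\Big|\leq cp^{1/2}.
\end{equation}
\end{enumerate}
\end{defin}

In sums over $\PP^1(\F_p)$ we represent each point by a fixed nonzero vector. By (a), the summand in (\ref{eq_corr}) does not depend on this choice.

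\begin{lem}\label{lem_chi_P}
If $F$ is an admissible binary form of degree $D$, then $\chi\circ F$ has property $P(r,c)$ with $c=2rD+1$.
\end{lem}

\begin{proof}
Condition (a) holds with $\psi=\chi^D$. Let $\cZ$ be the set of zeros of $F$ whose multiplicity is not divisible by $\Delta$. The summand in (\ref{eq_corr}) is $\chi(G(t))$, where
\[ G(X)=\prod_{i=1}^rF(A_iX)F(A_{r+i}X)^{\Delta-1}.\]
A point that lies in $A_i^{-1}\cZ$ for exactly one $i$ is a zero of $G$ whose multiplicity is not divisible by $\Delta$. Since $\Delta\mid\deg G$, there are at least two such zeros, so one of them is finite. Now apply Lemma \ref{lem_Weil} to $G(T,1)$, which has at most $2rD$ distinct roots. The point at infinity contributes at most $1$.
\end{proof}

\subsection{Reduced bases}\label{sec_bases}
For the rest of this section and in \S\ref{sec_binary}, put
\[ Q=p^{1/(4r)},\]
and let $\cQ$ be the set of primes in $(Q,2Q]$. For $q\in\cQ$ there are $q+1$ sublattices $\Lambda\subset\Z^2$ of index $q$. They are the preimages of the lines in $\F_q^2$. For each one, fix a reduced basis $a_1,a_2$, so that in the Euclidean norm
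\[ 1\leq|a_1|\leq|a_2|,\qquad|a_1||a_2|\leq2q,\qquad\det(a_1,a_2)=q.\]
Let $A_\Lambda$ be the matrix with columns $a_1,a_2$. It is invertible modulo $p$.

For each power of two $U$, let $\cA_U$ be the set of these matrices, for all $q\in\cQ$, with $U\leq|a_1|<2U$. Only $O(\log p)$ of the sets $\cA_U$ are nonempty. Each has $O(Q^2)$ elements, and on $\cA_U$ we have
\begin{equation}\label{eq_shape}
|a_1|\leq2U,\qquad|a_2|\leq4Q/U.
\end{equation}

\begin{lem}\label{lem_pairs}
Let $s_1,s_2$ be distinct points of $\PP^1(\Fb)$. There are $O(Q^2)$ pairs $A,A'\in\cA_U$ such that $A^{-1}s_j=A'^{-1}s_j$ for $j=1,2$.
\end{lem}

\begin{proof}
For such a pair, with determinants $q$ and $q'$, put $B=A'\adj(A)$. This is an integer matrix of determinant $qq'$, and modulo $p$ it fixes $s_1$ and $s_2$. By (\ref{eq_shape}), its entries have absolute value at most $|a_1'||a_2|+|a_2'||a_1|\leq16Q$. Put
\[ v(B)=(B_{11}-B_{22},\,B_{12},\,B_{21}).\]

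The matrices over $\Fb$ that preserve the lines $s_1$ and $s_2$ form a two-dimensional space containing the identity. Hence the vectors $v(B)$, for all the pairs under consideration, are proportional to each other modulo $p$. The $2\times2$ minors formed from two of them are $O(Q^2)=O(p^{1/2})$, so these minors vanish in $\Z$. There is therefore a single primitive vector $(\alpha,\beta,\gamma)$ such that $v(B)=k(\alpha,\beta,\gamma)$ with $k\in\Z$ for every pair. If all the $v(B)$ vanish, we take this vector to be $(1,0,0)$. Writing $\tau$ for the trace of $B$ and $e=\alpha^2+4\beta\gamma$, we have
\[ \tau^2-4qq'=ek^2.\]

We claim that $e\neq0$. This is clear if all the $v(B)$ vanish. If some $v(B)$ is nonzero, then it is nonzero modulo $p$. That matrix $B$ is not scalar modulo $p$ and has two eigenlines, so its discriminant $ek^2$ is nonzero.

Since $(\tau,k)$ determines $B$, Lemma \ref{lem_norm} shows that there are $O(1)$ matrices $B$ for each pair $q,q'$. Fix $q$, $q'$ and $B$. We have $BA=qA'$. Thus $A$ determines $A'$, and the columns of $A$ lie in the kernel of $B$ modulo $q$. If $B\not\equiv0\pmod q$, this determines the lattice spanned by those columns, and hence determines $A$. If $B\equiv0\pmod q$, then $q^2\mid qq'$, so $q'=q$, and there are at most $q+1$ choices of $A$. Each case contributes $O(Q^2)$ pairs in total.
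\end{proof}

\subsection{The moment bound}

\begin{prop}\label{prop_moment}
Let $K$ have property $P(r,c)$. For any complex numbers $|\gamma_A|\leq1$,
\[ \sum_{t\in\PP^1(\F_p)}\Big|\sum_{A\in\cA_U}\gamma_AK(At)\Big|^{2r}\ll_{r,c}p^{3/2}.\]
\end{prop}

\begin{proof}
Call $(A_1,\ldots,A_{2r})\in\cA_U^{2r}$ degenerate if no point lies in $A_i^{-1}\cZ$ for exactly one $i$. After expanding the power, the other tuples contribute $O(Q^{4r}p^{1/2})=O(p^{3/2})$ by (\ref{eq_corr}). Each degenerate tuple contributes $O(p)$. It therefore suffices to show that there are $O(Q^{2r})$ degenerate tuples.

Write $\cZ=\{s_1,\ldots,s_m\}$. For $z_1,\ldots,z_m\in\PP^1(\Fb)$, define
\[ \rho(z_1,\ldots,z_m)=\#\{A\in\cA_U:A^{-1}s_j=z_j\text{ for }1\leq j\leq m\}.\]
Since $m\geq2$, Lemma \ref{lem_pairs} gives $\|\rho\|_2^2\ll Q^2$.

A degenerate tuple partitions the pairs $(i,j)$ into blocks, according to the value of $A_i^{-1}s_j$. Each block has at least two elements, and the elements of a block have different first indices $i$. There are $O_{r,c}(1)$ such partitions. Fix one, let $b(i,j)$ be the block containing $(i,j)$, and introduce a variable $z_b$ for each block. The number of tuples giving this partition is at most
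\[ \sum_{(z_b)}\prod_{i=1}^{2r}\rho(z_{b(i,1)},\ldots,z_{b(i,m)}).\]
Each variable occurs in at least two factors, and at most once in any factor. By Lemma \ref{lem_Finner}, the sum is at most $\|\rho\|_2^{2r}\ll Q^{2r}$.
\end{proof}

\section{Application of the moment bound to binary forms}\label{sec_binary}

We write $\sum^*$ for a sum over primitive vectors in $\Z^2$. Theorem \ref{thm_binary} will be deduced from the following result.

\begin{thm}\label{thm_primitive}
Let $K$ have property $P(r,c)$, and let $1\leq H\leq p^{1/2}$ and $Y\geq1$. Let $W$ be smooth and supported in $[-2,2]^2$, with $|\partial^\alpha W|\leq Y^{|\alpha|}$ for $|\alpha|\leq2$. Then
\[ S^*:=\sideset{}{^*}\sum_xK(x)W(x/H)\ll_{r,c,\ep}Y^{\frac1r}H^{2-\frac1r}p^{\frac{2r+1}{8r^2}+\ep}.\]
\end{thm}

\subsection{Proof of Theorem \ref{thm_primitive}}
The trivial bound suffices if $H<p^{1/4}$, so we assume that $H\geq p^{1/4}\geq Q$.

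\subsubsection{Averaging over sublattices}
Fix $q\in\cQ$. A primitive vector $x$ lies in exactly one sublattice $\Lambda$ of index $q$, and then $x=A_\Lambda z$ with $z$ primitive. Conversely, let $z$ be primitive and put $x=A_\Lambda z$. Since $\adj(A_\Lambda)x=qz$, either $x$ is primitive or $x$ is a nonzero element of $q\Z^2$. There are $O(H^2/q^2)$ vectors of the second kind in $[-2H,2H]^2$, and each arises from at most $q+1$ pairs $(\Lambda,z)$. Hence
\[ S^*=\sum_{[\Z^2:\Lambda]=q}\ \sideset{}{^*}\sum_zK(A_\Lambda z)W(A_\Lambda z/H)+O(H^2/Q).\]
We average this over $q$. Since $\#\cQ\gg Q/\log p$, we obtain
\begin{equation}\label{eq_bilinear}
S^*\ll\frac{(\log p)^2}{Q}\max_US_U+\frac{H^2}{Q},\qquad S_U=\sideset{}{^*}\sum_z\Big|\sum_{A\in\cA_U}K(Az)W(Az/H)\Big|.
\end{equation}

\subsubsection{The range of $z$}
Fix $U$. If $A\in\cA_U$ and $x=Az\in[-2H,2H]^2$, then Cramer's rule and (\ref{eq_shape}) give
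\[ |z_1|\leq Z_1:=12H/U,\qquad|z_2|\leq Z_2:=6HU/Q.\]
This box contains $O(1+Z_1Z_2)=O(H^2/Q)$ primitive vectors. If $z$ and $z'\neq\pm z$ are two of them, then
\[ 0<|\det(z,z')|\leq2Z_1Z_2=144H^2/Q<p.\]
So the map $z\mapsto[z]\in\PP^1(\F_p)$ is at most two-to-one on these vectors.

\subsubsection{Separating the variables}
For $A\in\cA_U$, $t\in\PP^1(\F_p)$ and $u\in\R^2$, put
\[ W_A(u)=W\Big(\frac{Z_1u_1a_1+Z_2u_2a_2}{H}\Big),\qquad G_t(u)=\sum_{A\in\cA_U}K(At)W_A(u).\]
The function $W_A$ is supported in $[-1,1]^2$. By (\ref{eq_shape}) we have $Z_i|a_i|\leq24H$, so $\partial^\alpha W_A\ll Y^{|\alpha|}$ for $|\alpha|\leq 2$. We apply Lemma \ref{lem_Sobolev} to each $G_t$ and sum over $t$. For each fixed $u$ and $\alpha$ we then apply Proposition \ref{prop_moment}, with the bounded coefficients $Y^{-|\alpha|}\partial^\alpha W_A(u)$. The result is
\[ \sum_{t\in\PP^1(\F_p)}\sup_u|G_t(u)|^{2r}\ll Y^2p^{3/2}.\]

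By Definition \ref{def_P}(a), the term of $S_U$ indexed by $z$ equals $|G_{[z]}(z_1/Z_1,z_2/Z_2)|$. H\"older's inequality now gives
\[ S_U\ll(H^2/Q)^{1-\frac1{2r}}\,Y^{\frac1r}p^{\frac3{4r}}.\]
We insert this in (\ref{eq_bilinear}). With $Q=p^{1/(4r)}$ we have
\[ Q^{-2+\frac1{2r}}p^{\frac3{4r}}=p^{\frac1{4r}+\frac1{8r^2}}.\]
Also $H^2/Q\leq H^{2-1/r}p^{1/(4r)}$, because $H\leq p^{1/2}$. This proves Theorem \ref{thm_primitive}. \qed

\subsection{Deduction of Theorem \ref{thm_binary}}\label{sec_deduce_binary}
We argue for any $K$ with property $P(r,c)$. This includes $\chi\circ F$, by Lemma \ref{lem_chi_P}.

First we remove the restriction to primitive vectors. Write $x=gx'$ with $x'$ primitive and $1\leq g\leq2H$, so that $K(x)=\psi(g)K(x')$. The terms with $g>H$, together with $x=0$, contribute $O(H)$. For $g\leq H$ we apply Theorem \ref{thm_primitive} with $H/g$ in place of $H$. Since $\sum_{g\leq H}g^{-2+1/r}\ll\log p$, the bound of Theorem \ref{thm_primitive} also holds for the sum over all $x\in\Z^2$. Taking $Y=1$ proves (i).

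For (ii), put
\[ Y=H^{\frac1{r+1}}p^{-\frac{2r+1}{8r(r+1)}}.\]
The claim is that the sum is $O(H^2Y^{-1}p^\ep)$. This is trivial if $Y<1$, so we assume $1\leq Y\leq H$. Fix a smooth function $\phi\geq0$ of integral $1$ supported in $[-1,1]^2$. Let $W$ be the convolution of $Y^2\phi(Y\,\cdot)$ with the indicator function of $H^{-1}R$. Then $W$ is supported in $[-2,2]^2$ and $\partial^\alpha W\ll Y^{|\alpha|}$ for $|\alpha|\leq2$. Moreover, $W(x/H)$ agrees with the indicator function of $R$ unless $x$ is within $O(H/Y)$ of the boundary of $R$. By convexity there are $O(H^2/Y)$ such lattice points. Thus the sum over $R$ is
\[ \ll H^2Y^{-1}+Y^{\frac1r}H^{2-\frac1r}p^{\frac{2r+1}{8r^2}+\ep}\ll H^2Y^{-1}p^\ep.\]
The same argument applies to the sum over the primitive vectors in $R$. \qed

\subsection{Deduction of Theorem \ref{thm_simple}}
If $F$ is admissible, apply Theorem \ref{thm_binary}(ii) with $r=\lceil1/(4\kappa)\rceil$. This gives the result for any $\delta<2\kappa^2/(1+8\kappa)$.

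Otherwise $F$ is a constant times $L^eg^\Delta$, where $L$ is a linear form over $\F_p$ and $\Delta\nmid e$. The form $g$ vanishes modulo $p$ at $O_D(H)$ points of the square. At the other points, $\chi(F)$ is a fixed multiple of $\chi^e(L)$. Apply (\ref{eq_Burgess}) to the nonprincipal character $\chi^e$, in a variable that occurs in $L$. \qed

\section{Forms in $n$ variables: the sum over one sublattice}\label{sec_shift}

In this section and the next, implied constants may depend on $n,D,\Delta,r,\ep$. Write $F=g^\Delta h$ as in the definition of admissibility. The form $g$ vanishes modulo $p$ at $O(H^{n-1})$ integer points of a cube of side $2H$, so
\begin{equation}\label{eq_h}
S(F,R)=S(h,R)+O(H^{n-1}).
\end{equation}
We therefore work with $h$. For $b\in\Z$, put $\ell_b(x)=x_n-bx_{n-1}$.

\begin{lem}\label{lem_dehom}
Let $b,q\in\Z$ with $p\nmid q$, and define a polynomial in $w=(w_1,\ldots,w_{n-1})$ by
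\[ f(w)=h(w,\,q+bw_{n-1}).\]
Then $f$ is $\Delta$-th-power-free, and it is not invariant under any nonzero translation in $\Fb^{\,n-1}$.
\end{lem}

\begin{proof}
The polynomial $f$ is the dehomogenization of $h$ with respect to $\ell_b/q$. Distinct irreducible factors of $h$ other than $\ell_b$ dehomogenize to distinct irreducible polynomials. This gives the first claim.

Suppose that $f(w+v)=f(w)$ with $v\neq0$. Then $f(w+tv)=f(w)$ for all $t\in\F_p$, and hence identically in $t$, since $p>D$. Homogenizing, we see that $h$ is invariant under translation by all multiples of $(v,bv_{n-1})$. So the partial derivatives of $h$ are linearly dependent over $\Fb$, and hence over $\F_p$. Since $p>D$, a change of variables in $\GL_n(\F_p)$ then makes $h$ independent of one variable. This contradicts admissibility.
\end{proof}

\begin{prop}\label{prop_sublattice}
Let $r\geq n-1$, let $\Theta$ be as in (\ref{eq_Theta}), and put $M=\lceil p^{1/(2\Theta)}\rceil$. Let $H\leq p^{1/2}$, and let $R$ be a convex subset of $N+[-H,H]^n$ for some $N\in\R^n$. Suppose that $b\in\Z$ and $L\geq1$ are such that $|\ell_b(x)|\leq2LH$ on $R$. Then for any integer $q$ with $8L<q\leq H$,
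\[ S_{b,q}:=\sum_{\substack{x\in R\cap\Z^n\\ q\mid\ell_b(x),\ \ell_b(x)\neq0}}\chi(h(x))\ll\frac{H^n}{q}\Bigg(\frac{L^2M}{q}+p^\ep\bigg(\frac{qLp^{(n-1)/2}}{H^n}\bigg)^{\frac1{2r}}\Bigg).\]
\end{prop}

\begin{proof}
Put $d=n-1$ and $J=2LH/q$, so that $J<H$. The points of the sum are $x=(y,\,qk+by_d)$, where $0<|k|\leq J$ and $y$ runs over the integer points of
\[ R_k=\{y\in\R^d:(y,\,qk+by_d)\in R\}.\]
Each $R_k$ is a convex subset of a fixed cube of side $2H$. With $f$ as in Lemma \ref{lem_dehom}, homogeneity gives
\[ \chi(h(x))=\chi(k)^{\deg h}\chi(f(y/k)),\]
where $y/k$ is computed in $\F_p^d$.

\emph{Shifting.} A line parallel to a coordinate axis meets $R_k$ in an interval. So translating $R_k$ by a unit coordinate vector changes its set of integer points by $O(H^{d-1})$ elements. Hence for $m\in[1,M]^d\cap\Z^d$, replacing $y$ by $y+km$ in the summand changes the sum over $R_k$ by $O(JMH^{d-1})$. Summed over $k$, this error is $O(J^2MH^{d-1})=O(H^nL^2M/q^2)$. Averaging over $m$, we obtain
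\begin{equation}\label{eq_shifted}
S_{b,q}\ll\sum_{w\in\F_p^d}\nu(w)\Big|\frac1{M^d}\sum_{m\in[1,M]^d\cap\Z^d}\chi(f(w+m))\Big|+\frac{H^nL^2M}{q^2}.
\end{equation}
Here $\nu(w)$ is the number of pairs $(y,k)$ as above with $y\equiv kw\pmod p$.

\emph{The multiplicities.} Given $y$, the last coordinate of $x$ lies in one residue class modulo $q$. Since $q\leq H$, this shows that $\sum_w\nu(w)\ll H^n/q$.

Next, $\sum_w\nu(w)^2$ counts the solutions of $yk'\equiv y'k\pmod p$. By symmetry we may assume $|k'|\leq|k|$. Fix $k$, $k'$ and an index $i$. The difference $(u,u')$ of two solutions $(y_i,y_i')$ satisfies
\[ uk'\equiv u'k\pmod p,\qquad|uk'-u'k|\leq4HJ=8LH^2/q<p.\]
Thus $uk'=u'k$. In particular, $u$ determines $u'$ and is a multiple of $k/\gcd(k,k')$. Since $|k|\leq H$, there are $O(H\gcd(k,k')/|k|)$ solutions $(y_i,y_i')$. Therefore
\[ \sum_w\nu(w)^2\ll H^d\sum_{1\leq k'\leq k\leq J}\frac{\gcd(k,k')}{k}\ll H^dJ\log p\ll\frac{H^nL\log p}{q}.\]

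\emph{Conclusion.} We apply H\"older's inequality, followed by Corollary \ref{cor_Xu}, which is available by Lemma \ref{lem_dehom}. The sum over $w$ in (\ref{eq_shifted}) is
\[ \ll\Big(\sum_w\nu(w)\Big)^{1-\frac1r}\Big(\sum_w\nu(w)^2\Big)^{\frac1{2r}}p^{\frac d{4r}}\ll\Big(\frac{H^n}{q}\Big)^{1-\frac1{2r}}L^{\frac1{2r}}p^{\frac{n-1}{4r}+\ep}.\qedhere\]
\end{proof}

\section{Combining the estimates}\label{sec_combine}

\subsection{A variance estimate}
We show that, on average, the sublattices of Proposition \ref{prop_sublattice} cover a square almost evenly.

\begin{lem}\label{lem_variance}
Let $L\geq1$ be an integer, and suppose that $Q\geq 2L$ and $QL\leq H\leq p$. Let $\cQ$ be the set of primes in $(Q,2Q]$, and put $\sigma=\sum_{q\in\cQ}1/q$. For $x\in\Z^2$ define
\[ \omega_b(x)=\#\{q\in\cQ:q\mid x_2-bx_1,\ x_2\neq bx_1\},\qquad\mu(x)=\frac1{L\sigma}\sum_{b=1}^L\omega_b(x).\]
Then
\[ \sum_{x\in[-H,H]^2\cap\Z^2}(\mu(x)-1)^2\ll H^2\Big(\frac{QL}{H}+\frac{(\log p)^2}{L}\Big).\]
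\end{lem}

\begin{proof}
All sums over $x$ are over the square. Let $V$ be the number of its integer points, and note that $\sigma\gg1/\log p$. Summing first over $x_2$ gives
\[ \sum_x\omega_b(x)=V\sigma(1+O(Q/H)).\]
Since $\omega_b(x)\ll\log p$ on the square, we also have $\sum_x\omega_b(x)^2\ll V\sigma\log p$.

Now let $b\neq b'$ and $q,q'\in\cQ$, where $q=q'$ is allowed. Consider the homomorphism
\[ \Z^2\to\Z/q\Z\times\Z/q'\Z,\qquad x\mapsto(x_2-bx_1,\ x_2-b'x_1),\]
and let $\Gamma$ be its kernel. The vector $(t,s+bt)$ maps to $(s,\,s+(b-b')t)$, and $b-b'$ is invertible modulo $q'$. So the vectors $(t,s+bt)$ with $0\leq s<q$ and $0\leq t<q'$ lie in distinct cosets of $\Gamma$. They have length $O(QL)$. Adding them to the points of $\Gamma$ in the square gives distinct points of a square of side $2H+O(QL)$. Hence $\Gamma$ has at most $V(1+O(QL/H))/(qq')$ points in the square. Summing over $q$ and $q'$ gives
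\[ \sum_x\omega_b(x)\omega_{b'}(x)\leq V\sigma^2(1+O(QL/H)).\]
The lemma follows on expanding $(\mu-1)^2$ and inserting these three estimates.
\end{proof}

\subsection{Proof of Theorem \ref{thm_two}}
Define $Y$ by
\[ Y^{2r+7}=H^np^{-\frac{n-1}2-\frac1{2\Theta}}.\]
We must show that $S(F,R)\ll H^nY^{-1}p^\ep$, so we may assume that $Y$ exceeds a large constant. Put $M=\lceil p^{1/(2\Theta)}\rceil$. Since $H\leq p^{1/2}$ and $2r+7\geq9$, we have $MY^9\leq MY^{2r+7}\leq2H$. In particular, the error term in (\ref{eq_h}) is acceptable. We choose
\[ L=\lceil Y^2\rceil,\qquad Q=L^2MY.\]
Then
\begin{equation}\label{eq_parameters}
QL\ll MY^7\ll H/Y^2.
\end{equation}
As $Y$ is large, we have $8L<Q$, $2Q\leq H$ and $QL\leq H$.

Let $\cQ$, $\sigma$ and $\mu$ be as in Lemma \ref{lem_variance}. Since $N_{n-1}=N_n=0$, every $x\in R$ has $(x_{n-1},x_n)\in[-H,H]^2$. By Cauchy--Schwarz, Lemma \ref{lem_variance} and (\ref{eq_parameters}),
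\[ \sum_{x\in R\cap\Z^n}|\mu(x_{n-1},x_n)-1|\ll H^nY^{-1}\log p.\]
Inserting the weight $\mu$ into $S(h,R)$ therefore gives
\begin{equation}\label{eq_average}
S(h,R)=\frac1{L\sigma}\sum_{b=1}^L\sum_{q\in\cQ}S_{b,q}+O(H^nY^{-1}\log p).
\end{equation}

For $1\leq b\leq L$ we have $|\ell_b(x)|\leq2LH$ on $R$, so Proposition \ref{prop_sublattice} applies. For $q\in\cQ$,
\[ \frac{L^2M}{q}\leq\frac1Y,\qquad\frac{qLp^{(n-1)/2}}{H^n}\ll\frac{MY^7p^{(n-1)/2}}{H^n}\ll Y^{-2r}.\]
Thus $S_{b,q}\ll q^{-1}H^nY^{-1}p^\ep$, and (\ref{eq_average}) yields the required bound. For the last assertion of the theorem, choose $r$ so large that $1/(2\Theta)<n\kappa$. \qed

\subsection{Proof of Theorem \ref{thm_one}}
Fix $0<\eta<\kappa/3$. Now let $\cQ$ be the set of primes in $(p^\eta,p^\kappa]$. By Mertens' theorem,
\[ \sigma:=\sum_{q\in\cQ}\frac1q=\log(\kappa/\eta)+o(1).\]
For $t\neq0$ let $\omega(t)$ be the number of $q\in\cQ$ dividing $t$, and put $\omega(0)=0$. Then
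\[ \sum_{|t|\leq H}\omega(t)=2H\sigma+O(p^\kappa),\qquad\sum_{|t|\leq H}\omega(t)^2\leq2H(\sigma^2+\sigma).\]
Since $p^\kappa\leq H$, it follows that $\sum_{|t|\leq H}(\omega(t)-\sigma)^2\ll H\sigma$ for large $p$, with an absolute implied constant. Inserting the weight $\omega(x_n)/\sigma$ gives
\[ S(h,R)=\frac1\sigma\sum_{q\in\cQ}S_{0,q}+O_n(H^n\sigma^{-1/2}).\]

Choose $r$ so that $1/(2\Theta)\leq\eta/2$, and apply Proposition \ref{prop_sublattice} with $b=0$ and $L=1$. As $H^n\geq p^{(n-1)/2+n\kappa}$, we find that
\[ S_{0,q}\ll\frac{H^n}{q}\big(p^{-\eta/2}+p^{-\kappa/(2r)+\ep}\big).\]
Together with (\ref{eq_h}), this shows that
\[ \limsup_{p\to\infty}\ \sup H^{-n}|S(F,R)|\ll_n(\log(\kappa/\eta))^{-1/2},\]
where the supremum is over all the data allowed in the theorem. Let $\eta\to0$. \qed

\section{Examples: trace functions}\label{sec_examples}

Theorem \ref{thm_trace} follows from Theorem \ref{thm_primitive}, the argument of \S\ref{sec_deduce_binary}, and the next lemma.

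\begin{lem}\label{lem_trace_P}
Let $\cF$ be as in Theorem \ref{thm_trace}. Put $K(v)=t_{\cF}([v])$ for $v\neq0$, and $K(0)=0$. Then $K$ has property $P(r,c')$ for some $c'$ depending only on $r$ and $c$.
\end{lem}

\begin{proof}
Condition (a) holds with $\psi$ trivial, since $\cF$ has weight $0$ and rank at most $c$. Let $\cZ$ be the set of points at which $\cF$ is ramified. Put $\cF_i=A_i^*\cF$ and $\cF_{r+i}=A_{r+i}^*\cF^\vee$ for $1\leq i\leq r$. The sheaf $\mathcal G=\bigotimes_{i=1}^{2r}\cF_i$ is lisse and pure of weight $0$ on the affine curve $V'=\bigcap_iA_i^{-1}V$. The sum in (\ref{eq_corr}) is the sum of its trace function over $V'(\F_p)$.

Suppose that $s\in A_i^{-1}\cZ$ for exactly one $i$. Write $\mathcal G=\cF_i\otimes\mathcal H$, so that $\mathcal H$ is unramified at $s$. If $H^2_c(V'_{\Fb},\mathcal G)\neq0$, there is a nonzero map $\cF_i\to\mathcal H^\vee$ of representations of the geometric fundamental group of $V'$. This map is injective, because $\cF_i$ is geometrically irreducible. Then $\cF_i$ is unramified at $s$, which is a contradiction.

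Thus $H^2_c=0$, and $H^0_c=0$ because $V'$ is affine. The Grothendieck--Ogg--Shafarevich formula bounds $\dim H^1_c$ in terms of $r$ and $c$. By Deligne's theorem \cite[3.3.1]{Del80}, the eigenvalues of Frobenius on $H^1_c$ have modulus at most $p^{1/2}$. The trace formula now gives (\ref{eq_corr}).
\end{proof}

In the two examples below we use the fact that the tame geometric fundamental group of $\PP^1$ minus at most two points is abelian. Consequently, a geometrically irreducible tame sheaf of rank at least $2$ is ramified at three or more points.

\begin{example}[Kloosterman sums]\label{ex_Kl}
The normalized Kloosterman sheaf has rank $2$ and is lisse and pure of weight $0$ on $\mathbb G_m$. It has Swan conductor $1$ at $\infty$ and nontrivial unipotent monodromy at $0$, and its geometric monodromy group is $\mathrm{SL}_2$ \cite{Katz88}. For $k\geq1$, its $k$-th symmetric power is therefore geometrically irreducible, has conductor $O_k(1)$, and is tamely ramified at $0$. By the fact just recalled, it is also ramified at $\infty$. So Theorem \ref{thm_trace} applies to it.
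\end{example}

\begin{example}[Elliptic curves]\label{ex_E}
Let $E_T$ be as in Corollary \ref{cor_ST}, and let $p$ be large, so that the $j$-invariant is nonconstant modulo $p$. The normalized first cohomology of the smooth fibers is a tame lisse sheaf of rank $2$ and weight $0$, with geometric monodromy group $\mathrm{SL}_2$ \cite[\S3.5]{Del80}. For $k\geq1$, its $k$-th symmetric power is tame, geometrically irreducible and of conductor $O_{k,E}(1)$. It is ramified at three or more points, so Theorem \ref{thm_trace} applies to it.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor_ST}]
The Farey fractions of order $H$ in $(0,1]$ correspond to the primitive vectors in the triangle $0<x_1\leq x_2\leq H$. There are $\asymp H^2$ of them, and they are distinct modulo $p$. In particular, only $O(1)$ of them reduce to points at which the sheaf is not lisse.

Let $\theta_t$ be the angle attached to $t$. Up to a sign depending on $k$, the trace function of the $k$-th symmetric power is $\sin((k+1)\theta_t)/\sin\theta_t$. We apply Theorem \ref{thm_trace} with $r>1/(8\kappa)$ to the sheaves of Examples \ref{ex_Kl} and \ref{ex_E}. For each fixed $k\geq1$, the sum of this function over the Farey fractions is $O(H^2p^{-\delta})$ for some $\delta>0$. The corollary follows from Weyl's criterion for $\mathrm{SU}(2)$.
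\end{proof}

\end{document}
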